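\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1.1in,letterpaper]{geometry}
\usepackage{amssymb,amsthm,enumitem,hyperref}
\allowdisplaybreaks
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diag}{\operatorname{diag}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title[Onsager's exponent for 1D conservation laws]{Onsager's conjecture for continuous solutions to 1D hyperbolic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35L65, 35L45, 35D30}
\keywords{Conservation laws, entropy solutions, anomalous dissipation, Onsager's conjecture}

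\begin{document}
\begin{abstract}
Weak solutions of a system of conservation laws conserve entropy if they are H\"older continuous with exponent larger than $1/3$. We show that this exponent is sharp in the class of one-dimensional strictly hyperbolic systems. We construct a smooth $7\times7$ system with a uniformly convex entropy, and an entropy solution which belongs to $C^\beta$ for every $\beta<1/3$ and dissipates a positive amount of entropy, although it has no shock. More generally, for every $0<\alpha\le1/3$ we show that the smallest Hausdorff dimension of a set carrying the dissipation, among entropy solutions in $\bigcap_{\beta<\alpha}C^\beta$, is $(1+\alpha)/(1-\alpha)$. The proof does not use convex integration. It is based on an explicit cascade of resonant reflections.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The purpose of this paper is to determine how regular a solution of a one-dimensional conservation law can be while still dissipating entropy. We consider systems
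\begin{equation}\label{eq cons}
\p_t u+\p_x f(u)=0,\qquad (t,x)\in\R^2,
\end{equation}
where the flux $f$ is $C^\infty$ on an open ball $\mathcal V$ of the state space. The system is strictly hyperbolic if $Df(u)$ has real and simple eigenvalues for all $u\in\mathcal V$. An entropy pair is a pair of smooth functions $(\eta,q)$ with $Dq=D\eta\,Df$.

In the classical picture of such systems, irreversibility is produced by shocks, and admissibility is decided by a test on the shock set (see Dafermos \cite{Daf}). This picture is correct for small BV solutions, which Bressan and De Lellis \cite{BDL} proved to be unique under the Liu condition. Chen, Vasseur and Yu \cite{CVY} showed that the Liu condition does not suffice outside BV, by constructing non-unique continuous solutions of certain $2\times2$ systems. Their construction gives no H\"older exponent, and it is not known whether their solutions satisfy an entropy inequality. They ask what role a convex entropy plays for continuous solutions.

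A first answer comes from the circle of ideas around Onsager's conjecture. Bardos, Gwiazda, \'Swierczewska-Gwiazda, Titi and Wiedemann \cite{BGSTW} proved that, for every system, weak solutions in $C^\beta$ with $\beta>1/3$ conserve every entropy (see also \cite{GMS}). Shocks show that $1/3$ is optimal in the scale $B^\beta_{3,\infty}$, but they say nothing about continuous solutions. For these, one dimension looks very rigid: each wave travels at its own speed, and continuous solutions of a scalar law never dissipate. We show that the exponent $1/3$ is nevertheless sharp.

\subsection{Main result}
We write $C^\beta$ for the bounded functions which are H\"older continuous with exponent $\beta$ in $(t,x)$, and $C^{\alpha-}=\bigcap_{\beta<\alpha}C^\beta$.

\begin{definition}
Let $(\eta,q)$ be an entropy pair with $\eta$ convex. A distributional solution $u$ of \eqref{eq cons} with values in a compact subset of $\mathcal V$ is an entropy solution if
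\[
\mu:=-\p_t\eta(u)-\p_xq(u)
\]
is a nonnegative measure. We call $\mu$ the dissipation of $u$.
\end{definition}

\begin{theorem}\label{thm main}
There exist a strictly hyperbolic $7\times7$ system \eqref{eq cons} with $C^\infty$ flux and a uniformly convex $C^\infty$ entropy, and an entropy solution
\[
u\in C^\beta(\R^2)\quad\text{for every }\beta<\tfrac13,
\]
whose dissipation is a nonzero measure with compact support in $\{t>0\}$.
\end{theorem}

This is the case $\alpha=1/3$ of the following statement, which also describes the size of the set where the dissipation takes place.

\begin{theorem}\label{thm dim}
Let $0<\alpha\le1/3$ and $D_\alpha=\frac{1+\alpha}{1-\alpha}\in(1,2]$.
\begin{enumerate}[label=\rm(\roman*)]
\item For any system \eqref{eq cons}, the dissipation of an entropy solution in $C^{\alpha-}$ vanishes on every Borel set of Hausdorff dimension less than $D_\alpha$.
\item There exist a system as in Theorem \ref{thm main} and an entropy solution in $C^{\alpha-}(\R^2)$ whose dissipation is nonzero and has a compact support, contained in $\{t>0\}$, of Hausdorff dimension exactly $D_\alpha$.
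\end{enumerate}
\end{theorem}

Part (i) is a short adaptation of the intermittency bounds proved for the incompressible Euler equations by De Rosa and Isett \cite{DRI} and by De Rosa, Drivas, Inversi and Isett \cite{DRDII}. The new content is part (ii).

\begin{remark}
The function $u(-t,-x)$ solves the same system. It has no discontinuity, so it passes every test on shocks, and it violates the entropy inequality. Hence no condition on shocks implies the entropy inequality in $C^\beta$ for $\beta<1/3$.
\end{remark}

\begin{remark}
For scalar laws in one dimension, continuous solutions do not dissipate \cite{Daf06}, and the dissipation of a bounded entropy solution is concentrated on countably many Lipschitz curves \cite{BM}. Both properties fail for strictly hyperbolic systems, by Theorem \ref{thm dim}.
\end{remark}

For the incompressible Euler equations, the sharpness of $1/3$ is due to Isett \cite{Isett}, and was extended to solutions with decreasing energy in \cite{BDSV}. For the isentropic Euler equations in three dimensions, Giri and Kwon \cite{GK} constructed entropy solutions in $C^{1/7-}$. These constructions use waves oscillating in several space directions.

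In one dimension, Krupa \cite{Krupa} and Lorent and Peng \cite{LP} recently applied convex integration to the $p$-system with one entropy. In particular, \cite{LP} gives infinitely many dissipative solutions for some Riemann data. These results concern bounded solutions, with no continuity. Cheng, Faile and Krupa \cite{CFK} proved that the non-uniqueness of \cite{CVY} cannot occur above $C^{1/2}$ for small solutions of genuinely nonlinear $2\times2$ systems, and they point to continuous solutions with intermediate regularity and an entropy condition as an open case. We are not aware of an earlier example of a continuous entropy solution with nonzero dissipation for a strictly hyperbolic system in one dimension, with any modulus of continuity.

\subsection{Comment on the scope}
Theorem \ref{thm main} and \cite{BGSTW} identify the threshold for the class of all smooth strictly hyperbolic systems. A particular system may have a lower threshold, as scalar laws do. Our system is built for the purpose and is not genuinely nonlinear. We make no claim about the endpoint $C^{1/3}$, or about uniqueness.

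\subsection{Example}
The mechanism is already present in an explicit $5\times5$ system. For $s\in\R^3$, let
\[
A^0(s)=\begin{pmatrix}4-s_3&2s_1+s_2\\2s_1+s_2&5\end{pmatrix},\qquad
A^1(s)=\begin{pmatrix}2+s_3&s_2\\s_2&1\end{pmatrix},
\]
and let $\Gamma=\diag(c_1,c_2,c_3)=\diag(0,1,-1)$. Consider, for $w\in\R^2$,
\begin{equation}\label{example}
\left\{\begin{aligned}
&\p_t\big(A^0(s)w\big)+\p_x\big(A^1(s)w\big)=-\p_xG,\\
&\p_ts+\Gamma\p_xs=0.
\end{aligned}\right.
\end{equation}
For $G=0$ this is a system of the form \eqref{eq cons} in the variables $(V,s)$, where $V=A^0(s)w$. Its speeds at the origin are $-1,0,\frac15,\frac12,1$. Since $\p_{s_k}A^1=c_k\p_{s_k}A^0$, it has the entropy pair
\[
\eta_0=\tfrac12w\cdot A^0w+\tfrac12|s|^2,\qquad q_0=\tfrac12w\cdot A^1w+\tfrac12s\cdot\Gamma s,
\]
and $\eta_0$ is uniformly convex in $(V,s)$ near the origin.

\begin{theorem}\label{thm ex}
Let $0<\alpha\le1/3$ and $0<\epsilon<1$. There exist $G\in C_c^\infty(\R^2;\R^2)$ and a solution $(w,s)\in C^{\alpha-}(\R^2)$ of \eqref{example} with the following properties.
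\begin{enumerate}[label=\rm(\roman*)]
\item $w(0,\cdot)\in C_c^\infty$, and $w=0$ for $t\ge1$.
\item The functions $w\cdot\p_tG$ and $w\cdot\p_xG$ are $C^\infty$. Their $C^3$ norms, the $C^3$ norm of $G$, and $\|(w,s)\|_{L^\infty}$ are at most $\epsilon$. The support of $G$ lies within distance $\epsilon$ of the origin.
\item We have $\p_t\eta_0+\p_xq_0=-w\cdot\p_xG-\mu$, where $\mu$ is a nonzero nonnegative measure, supported in a compact subset of $\{t>0\}$ of Hausdorff dimension at most $D_\alpha$.
\end{enumerate}
\end{theorem}

Section \ref{sec ideas} explains the idea of the proof. Section \ref{sec mirrors} introduces the building blocks, and Section \ref{sec medium} arranges them in space-time. The induction and the proof of Theorem \ref{thm ex} are in Section \ref{sec induct}. In Section \ref{sec source} we remove the source $G$ by adding two equations, and in Section \ref{sec proof} we prove Theorem \ref{thm dim}. The estimates on the building blocks are collected in Appendix \ref{sec app}.

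\section{Ideas of the proof}\label{sec ideas}

We use the coordinates
\[
y_1=x,\qquad y_2=\tfrac12(t-x),\qquad y_3=y_1+y_2.
\]
Points are written $(y_1,y_2)$, and distances are measured with $\max_{k=1,2,3}|y_k|$. The second line of \eqref{example} says that $s_k$ is an arbitrary function of $y_k$. We call $s$ the \emph{medium}. The left side of the first line is linear in $w$, and equals
\[
\LL_sw=B_1\p_{y_1}w+B_2\p_{y_2}w,\qquad
B_1=\begin{pmatrix}2+s_3&s_2\\s_2&1\end{pmatrix},\quad
B_2=\begin{pmatrix}1-s_3&s_1\\s_1&2\end{pmatrix},
\]
because $\p_{y_1}B_1+\p_{y_2}B_2=0$. For the same reason, when $s$ and $w$ are smooth,
\begin{equation}\label{energy}
\p_t\big(\tfrac12w\cdot A^0w\big)+\p_x\big(\tfrac12w\cdot A^1w\big)=w\cdot\LL_sw.
\end{equation}

Where $s=0$, the solutions of $\LL_sw=0$ are sums of \emph{fast waves} $g(\xi_+)e_1$ and \emph{slow waves} $h(\xi_-)e_2$, with
\[
\xi_+=2y_2-y_1,\qquad\xi_-=2y_1-y_2.
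\]
They travel in the directions $(2,1)$ and $(1,2)$. Where $s_1=s_2=0$, slow waves are unchanged and fast waves take the form
\begin{equation}\label{tuned}
g\big(\xi_++\Theta(y_3)\big)e_1,\qquad\Theta'=s_3.
\end{equation}

A thin layer in which $s_1$ oscillates acts as a moving Bragg mirror. It converts a resonant fast wave into a slow wave of twice the frequency, and it exchanges no energy with them. A layer of $s_2$ converts a slow wave into a fast wave, and doubles the frequency again. Repeating this sends the energy of $w$ to infinite frequency in finite time.

To keep H\"older bounds, the energy must be divided on the way. At frequency $\lambda$, both the waves and the mirrors may have amplitude $\lambda^{-\alpha}$. Such a mirror needs a thickness $\ell=\lambda^{-(1-\alpha)}$. A pulse of width $\ell$ carries the energy $\lambda^{-2\alpha}\ell=\lambda^{-(1+\alpha)}$. We therefore need $\lambda^{1+\alpha}$ pulses, each in its own cell of size $\ell$. These cells fit in the plane exactly when
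\[
1+\alpha\le2(1-\alpha),\qquad\text{that is,}\qquad\alpha\le\tfrac13.
\]
They form a tree, whose limit set has dimension $D_\alpha$.

There are three difficulties. First, a mirror is a strip across the whole plane, and it meets many cells and many waves. We place the cells on nested lattices, so that cells which share a strip need the same mirror, and we show that non-resonant mirrors are transparent to all orders.

Second, a mirror of amplitude $\lambda^{-\alpha}$ only acts on a band of relative width $\lambda^{-\alpha}$. At each stage we must cut the spectrum of a pulse into narrower bands, and then bring all the bands to one common frequency. This is the role of $s_3$, which changes the Doppler factor of a mirror.

Third, no reflection is perfect. We make all unwanted waves smaller than every power of their scale and cut them off. The resulting source is then $C^\infty$, and it can be built into the flux.

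The use of a rough coefficient which conserves the energy of a linear equation is modeled on anomalous dissipation for passive scalars \cite{DEIJ,CCS}. The tree is a version of the $\beta$-model \cite{FSN}, and the idea of a cascade assembled from elementary gates is in the spirit of Tao \cite{Tao}. The perfect mirrors of Lemma \ref{lem total} are iterated composite pulses from magnetic resonance \cite{TPG}, with the five phases of \cite{GSHV}. Adapting the nonlinearity to a previously constructed object is familiar from \cite{MS}.

\section{Mirrors and approximation scheme}\label{sec mirrors}

\subsection{Parameters}
Fix $0<\alpha\le1/3$. For $n\ge1$ let
\[
\gamma_n=2^{-\alpha n^2},\quad K_n=n^4,\quad
N_n=\big\lceil2^{(1+\alpha)n}/n^2\big\rceil,\quad L_n=\big\lceil2^{2(1-\alpha)n}/n\big\rceil.
\]
Starting from $\lambda_1=d_1=1$, define
\[
\lambda_{n+1}=4^{n+1}(1+10\gamma_n)\lambda_n,\qquad d_{n+1}=d_n/L_n,\qquad\ell_n=\frac{K_n^5}{\lambda_n\gamma_{n+1}}.
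\]
At stage $n$, the number $\lambda_n$ is the frequency of the incoming pulse, $\gamma_n$ is its relative bandwidth, $d_n$ is the lattice spacing, and $\ell_n$ bounds the thickness of the mirrors. We have
\begin{equation}\label{sizes}
\lambda_n=2^{n^2+O(n)},\qquad d_n=n!\,2^{-(1-\alpha)n^2+O(n)},\qquad
\sum_{n'\ge n}\frac{\ell_{n'}}{d_{n'+1}}\le\frac{2^{O(n)}}{n!}.
\end{equation}
The assumption $\alpha\le1/3$ gives $L_n/N_n\to\infty$. We only use stages $n\ge n_0$ with $n_0$ large, so that
\begin{equation}\label{fit}
L_n\ge3000N_n,\qquad N_n\ge n.
\end{equation}
Constants and $o(\cdot)$ terms never depend on $n_0$, on the depth $m$ introduced below, or on the vertex of the tree.

A quantity is \emph{negligible at stage $n$} if it is bounded by $C_M2^{-Mn^2}$ for every $M$. A \emph{pulse} is a real function $g\in C_c^\infty(\R)$ with $\int g=0$. We write $\hat g(\omega)=\int ge^{-i\omega\xi}\,d\xi$. We say that $\hat g$ is negligible on a set $E$ if $\int_E(1+|\omega|)^j|\hat g|$ is negligible for every $j$, and that $g$ is negligible if this holds with $E=\R$.

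Fix an even function $\chi\ge0$ in $C_c^\infty(-1,1)$ with $\int\chi=1$, $\chi(0)>0$, and
\begin{equation}\label{gevrey}
|\hat\chi(\zeta)|+|\hat\chi'(\zeta)|\le Ce^{-|\zeta|^{1/2}}.
\end{equation}
Such bump functions exist in every Gevrey class of order between $1$ and $2$.

\subsection{Mirrors}
For a real $\varsigma\in L^1(\R)$ and $k\in\R$, consider the Zakharov--Shabat system
\begin{equation}\label{ZS}
\phi'(y)=-ik\varsigma(y)\begin{pmatrix}0&e^{-iky}\\e^{iky}&0\end{pmatrix}\phi(y).
\end{equation}
Its propagator from $-\infty$ to $+\infty$ has the form
\[
U(k)=\begin{pmatrix}T&-\bar R\\R&\bar T\end{pmatrix},\qquad|T|^2+|R|^2=1.
\]
The moduli $|T|$ and $|R|$ are even in $k$. Translating $\varsigma$ by $h$ leaves $T$ unchanged and multiplies $R$ by $e^{ikh}$. For a sum of profiles supported in disjoint intervals, $U$ is the ordered product of their propagators, and so $|R|$ is at most the sum of their $|R|$.

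The \emph{elementary mirror} with carrier $\kappa>0$, relative width $\sigma$ and strength $\delta$ is
\[
\varsigma_{\kappa,\sigma,\delta}(y)=2\delta\sigma\,\chi(\sigma\kappa y)\cos(\kappa y).
\]
The next two lemmas are proved in Appendix \ref{sec app}.

\begin{lemma}\label{lem elem}
There are $c,C>0$ such that the following holds for $\varsigma_{\kappa,\sigma,\delta}$ when $0<\sigma\le c$, $0<\delta\le2$ and $|k|\le2\kappa$. Write $\Delta=\big||k|/\kappa-1\big|$.
\begin{enumerate}[label=\rm(\alph*)]
\item $|R|\le4\delta$.
\item If $\delta\le c$ and $\Delta\le\sigma$, then $|R|\ge\delta/4$.
\item If $K\ge1$ and $\Delta\ge K^3\sigma$, then $|R|\le Ce^{-K/2}$.
\item If $\delta=\pi/2$, then $|T|\le C(\sigma+\Delta/\sigma)$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem total}
Let $n$ be large, $J_n=\lceil n^{3/2}\rceil$ and $\kappa>0$. There is a sum of $5^{J_n}$ disjointly supported translates of $\varsigma_{\kappa,\,50^{J_n}\gamma_n,\,\pi/2}$, supported in an interval of length $1/(\kappa\gamma_n)$, such that
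\[
|T(k)|\le2^{-n^3}\qquad\text{whenever }\big||k|/\kappa-1\big|\le\gamma_n.
\]
\end{lemma}

We call this profile the \emph{perfect mirror} of stage $n$ with carrier $\kappa$.

\subsection{Crossing a mirror}
A \emph{$1$-mirror} with profile $\varsigma$, normalized for $\theta$, is a translate of
\[
s_1(y_1)=3(1+\theta)(2+\theta)^{-1/2}\varsigma(y_1).
\]
Unless stated otherwise we take $\theta=0$. A \emph{$2$-mirror} is the same expression for $s_2(y_2)$, with $\theta=0$.

\begin{lemma}\label{lem cross}
Let $\theta$ and $\|\varsigma\|_{L^\infty}$ be small. Let $s_1$ be a $1$-mirror normalized for $\theta$, supported in an interval of length $\ell$, and let $s_2=0$, $s_3=\theta$. Put $\xi=(2+\theta)y_2-(1-\theta)y_1$. Given pulses $g,h$, there is a smooth solution of $\LL_sw=0$ equal to $(g(\xi),h(\xi_-))$ before the mirror and to $(g_*(\xi),h_*(\xi_-))$ after it. Here $g_*,h_*$ are pulses, and with $\rho=2+\theta$,
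\begin{equation}\label{scatter}
\begin{pmatrix}\hat g_*(\omega)\\\sqrt\rho\,\hat h_*(-\rho\omega)\end{pmatrix}
=U(k)\begin{pmatrix}\hat g(\omega)\\\sqrt\rho\,\hat h(-\rho\omega)\end{pmatrix},\qquad k=3(1+\theta)\omega.
\end{equation}
Inside the mirror, $w$ vanishes at distance more than $C\ell$ from the set where the incoming waves enter it. Moreover
\begin{equation}\label{cross bound}
\|\nabla^jw\|_{L^\infty}\le C\int|\omega|^j\big(|\hat g|+|\hat h|\big)\,d\omega,\qquad j=0,1.
\end{equation}
\end{lemma}

\begin{proof}
We have $B_1=\diag(\rho,1)$, so the system is symmetric hyperbolic with $y_1$ as time, and its speeds are bounded. This gives the solution and the statement on supports.

Let $\hat w(y_1,\Omega)$ be the Fourier transform in $y_2$, and $v=(1-\theta)/\rho$. Set
\[
\phi=\big(\sqrt\rho\,e^{i\Omega vy_1}\hat w_1,\ e^{2i\Omega y_1}\hat w_2\big).
\]
Then $\phi$ solves \eqref{ZS} with $k=(2-v)\Omega$. For $\Omega=\rho\omega$ we have $k=3(1+\theta)\omega$, and before the mirror $\phi=(\rho^{-1/2}\hat g(\omega),\hat h(-\rho\omega))$. This proves \eqref{scatter}. The outgoing functions have mean zero since $U(0)=I$.

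As $|\phi|$ does not depend on $y_1$, we obtain \eqref{cross bound} for $w$ and $\p_{y_2}w$. The equation then bounds $\p_{y_1}w$.
\end{proof}

When $s_3=0$, the system is invariant under exchanging $y_1$ with $y_2$, $s_1$ with $s_2$, and $w_1$ with $w_2$. So Lemma \ref{lem cross} also applies to $2$-mirrors. We will use three cases, in which an incoming wave has frequency $\omega$:
\begin{center}
\begin{tabular}{llll}
incoming wave & mirror & $|k|$ & converted frequency\\\hline
fast & $1$-mirror, $s_3=\theta$ & $3(1+\theta)|\omega|$ & $-(2+\theta)\omega$\\
slow & $2$-mirror, $s_3=0$ & $3|\omega|$ & $-2\omega$\\
slow & $1$-mirror, $s_3=0$ & $\frac32|\omega|$ & $-\omega/2$
\end{tabular}
\end{center}

\subsection{Cutting off a wave}\label{subsec cut}
In a region where $s=0$, a fast or slow wave given by a pulse can be written $\p_xH$. Here $H$ is a wave of the same type, whose profile is a multiple of the compactly supported primitive of the pulse. For a smooth scalar function $\vartheta$, we have
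\[
\LL_0\big(\p_x(\vartheta H)\big)+\p_xG=0,\qquad G=-\big(\p_t\vartheta\,A^0(0)+\p_x\vartheta\,A^1(0)\big)H.
\]
To \emph{cut off the wave at stage $n$} means to replace it by $\p_x(\vartheta H)$. The cutoff $\vartheta$ depends on one of $y_1,y_2$, and decreases from $1$ to $0$ strictly inside an interval of length $d_{n+1}/100$. If the pulse is negligible at stage $n$ and its support has length at most $1$, then by \eqref{sizes} both $G$ and $\p_x(\vartheta H)$ are negligible at stage $n$ in every $C^j$.

\subsection{Filtering}
Define the band $\Omega_n=\{\omega:\ ||\omega|/\lambda_n-1|\le\gamma_n\}$ and the weight
\[
\Phi_n(\omega)=\begin{cases}1,&\omega\in\Omega_n,\\ \exp\big(-n^3-|\omega/\lambda_n|^{1/3}\big),&\omega\notin\Omega_n.\end{cases}
\]

\begin{lemma}\label{lem filter}
For large $n$ there is a real $\varphi_n\in C_c^\infty(\R)$, supported in $|\xi|\le K_n^2/(\lambda_n\gamma_n)$, such that $(1+|\omega|/\lambda_n)|\hat\varphi_n|\le C_0\Phi_n$, and
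\[
|1-\hat\varphi_n(\omega)|\le Ce^{-K_n/4}\qquad\text{for }\big||\omega|/\lambda_n-1\big|\le\gamma_n/2.
\]
\end{lemma}

\begin{proof}
Let $b=\lambda_n\gamma_n/K_n^2$ and $E=\{||\omega|/\lambda_n-1|\le3\gamma_n/4\}$. Let $\varphi_n$ be $\chi(b\xi)/\chi(0)$ times the inverse Fourier transform of $1_E$. Then
\[
\hat\varphi_n(\omega)=\frac1{2\pi\chi(0)}\int_{(\omega-E)/b}\hat\chi(\zeta)\,d\zeta,
\]
which is bounded. On the half band, the domain of integration contains $|\zeta|\le K_n^2/4$. For $\omega\notin\Omega_n$, it is contained in $|\zeta|\ge K_n^2(1+|\omega|/\lambda_n)/12$. Both claims follow from \eqref{gevrey}.
\end{proof}

\section{Choice for the medium}\label{sec medium}

\subsection{The tree}
We define finite sets of vertices $P_n\subset d_n\Z^2$, starting from $P_{n_0}=\{0\}$. By Behrend's theorem \cite{Beh}, there is a set $I_n\subset\{1,\dots,N_n\}$ with no three distinct elements in arithmetic progression and with
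\[
|I_n|\ge N_ne^{-C\sqrt{\log N_n}}.
\]
Let $p\in P_n$, and write $d=d_{n+1}$, $N=N_n$, $I=I_n$. We use the local coordinates
\[
Y=(y-p)/d,\qquad Z=Y-(3n,3n),\qquad Y_3=Y_1+Y_2,\qquad Z_3=Z_1+Z_2.
\]
The \emph{skeleton} of $p$ consists of the following segments, each parallel to $(2,1)$ (fast) or to $(1,2)$ (slow).
\begin{enumerate}[label=\rm(S\arabic*)]
\item The staircase through $Y=(0,0),(2,1),(3,3),(5,4),\dots,(3n,3n)$.
\item The fast segment from $Z=0$ to $Z=(2N+1)(2,1)$. It contains the sites
\[
X_i=(2i-\tfrac14)(2,1),\qquad i\in I.
\]
\item For $i\in I$, the slow segment on the line $2Z_1-Z_2=6i-\frac34$ which starts at $X_i$, passes through the sites
\[
X_{ij}=(3i+j-\tfrac12,\,2j-\tfrac14),\qquad5N<j\le6N,
\]
and ends at the last of them.
\item The fast segments from $X_{ij}$ to $Z=(3i+j,2j)$.
\end{enumerate}
The points $Z=(3i+j,2j)$ are the \emph{children} of $p$, and $P_{n+1}$ is the set of all children of vertices of $P_n$. The children satisfy
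\begin{equation}\label{children}
Z_1>5N,\qquad Z_2>10N,\qquad15N<Z_3\le21N.
\end{equation}

\subsection{The mirrors of one vertex}
Write $K=K_n$, and set
\[
\nu=4^n\lambda_n,\qquad\nu'=\lambda_{n+1}/2=2(1+10\gamma_n)\nu,\qquad\sigma=\gamma_{n+1}/K^4.
\]
We attach the following layers to $p$, and we call them layers of stage $n$.

\smallskip\noindent{\bf Staircase.} For $1\le j\le n$, place a perfect $1$-mirror with carrier $3\cdot4^{j-1}\lambda_n$ at $Y_1=3j-1$, and a perfect $2$-mirror with carrier $6\cdot4^{j-1}\lambda_n$ at $Y_2=3j$.

\smallskip\noindent{\bf Selectors and tuners.} Call \emph{colors} the numbers $\nu(1+l\sigma/2)$, with $l\in\Z$ and $|l|\sigma/2\le\gamma_n$. There are $2^{2\alpha n+o(n)}$ of them. Assign a color $\nu_i$ to each $i\in I$, so that every color is used at least $r_n$ times, where $r_n$ is the integer part of $|I|$ divided by the number of colors. Put
\[
\delta_n=(K/r_n)^{1/2},\qquad\theta_i=\nu'/\nu_i-2,\qquad\kappa_i=3(1+\theta_i)\nu_i.
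\]
Then $r_n=2^{(1-\alpha)n+o(n)}$ and $\gamma_n\le\theta_i\le30\gamma_n$.

At $Z_1=4i-\frac12$, place the $1$-mirror with profile $\varsigma_{\kappa_i,\sigma,\delta_n}$, normalized for $\theta_i$. This is the $i$-th \emph{selector}. The $i$-th \emph{tuner} is
\[
s_3=\theta_i\,\tau\big(Z_3-6i+\tfrac34\big),
\]
where $\tau\in C_c^\infty(-\frac12,\frac12)$ is fixed and equals $1$ on $[-\frac14,\frac14]$. Both layers are centered at $X_i$.

\smallskip\noindent{\bf Rows.} For $5N<j\le6N$, place at $Z_2=2j-\frac14$ the $2$-mirror with profile $\varsigma_{3\nu',\gamma_{n+1},\delta_n'}$, where $\delta_n'=(K/N)^{1/2}$.

\smallskip
Every mirror of stage $n$ has thickness at most $\ell_n$, carrier at least $3\lambda_n$, and relative width at most $50^{J_n}\gamma_n$.

\subsection{The medium}
The layers of $s_k$ attached to $p\in P_n$ form a function $S_{k,n}(y_k-y_k(p))$, where $S_{k,n}$ does not depend on $p$. For a depth $m\ge n_0$, define
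\[
s^m_k(y_k)=\sum_{n=n_0}^m\ \sum_{a\in y_k(P_n)}S_{k,n}(y_k-a).
\]
Each value $a$ is counted once, even if it comes from several vertices. The terms of a given stage have disjoint supports. Their amplitude is at most $2^{-\alpha n^2+o(n^2)}$, and their derivative is at most $2^{(1-\alpha)n^2+o(n^2)}$. By interpolation, for every $\beta<\alpha$,
\begin{equation}\label{s holder}
s^m\to s\ \text{ in }C^\beta,\qquad\|s^m\|_{C^\beta}\le\sum_{n\ge n_0}2^{(\beta-\alpha)n^2+o(n^2)}.
\end{equation}

\begin{lemma}\label{lem geom}
Let $n_0\le n\le m$ and $p\in P_n$.
\begin{enumerate}[label=\rm(\alph*)]
\item On $|y_k-y_k(p)|\le d_n/10$, the function $s_k^m$ consists only of the layers of $p$ and of its descendants. These lie in $0\le y_k-y_k(p)\le d_n/100$.
\item The $k$-mirrors of stage $n$ have centers at least $d_{n+1}$ apart. Each is followed by an interval of length $d_{n+1}/100$ on which $s_k^m=0$.
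\item The parts {\rm(S1)}, {\rm(S2)} and {\rm(S4)} of the skeleton meet mirrors only at the corners of the staircase and at the sites, and meet no tuner except those of $p$.
\item Within distance $d_{n+1}/20$ of a point where the skeleton meets a $k$-mirror, the other two components of $s^m$ vanish. The only exception is the site $X_i$, near which $s_2^m=0$ and $s_3^m=\theta_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
The layers of $p$ lie in $1\le Y_k\le29N$, and so do its children. With \eqref{fit}, a downward induction gives the second statement of (a).

For another vertex $\tilde p\in P_n$, the difference $y_k(\tilde p)-y_k(p)$ is a multiple of $d_n$. If it is zero, then $\tilde p$ and its descendants define the same layers of $s_k$ as $p$ and its descendants. Otherwise their layers avoid the interval in (a). Finally, the layers of $p$ stay at distance at least $d/5$ from the value of $y_k$ at any child, by \eqref{children} and the position of the rows. An upward induction therefore excludes the layers of earlier stages. This proves (a).

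It follows that, near $p$, the layers of stages $n'>n$ lie in the strips $Z_k\in\Z+[0,\frac1{100}]$, and in the ranges $Z_1>5N$, $Z_2>10N$, $Z_3>15N$ respectively. Statements (b) and (c), as well as (d) at the corners and at the sites $X_i$, follow from the listed positions, since all $Z_k$ increase along the skeleton. It remains to check (d) on the slow segment issued from $X_i$, along which
\[
Z_2=2Z_1-6i+\tfrac34,\qquad Z_3=3Z_1-6i+\tfrac34.
\]

This segment meets the selector $i'>i$ at a point with $Z_2\le8N$ and
\[
Z_3=6(2i'-i)-\tfrac34\le12N.
\]
Since $I$ contains no progression, $2i'-i\notin I$. So no tuner and no $2$-mirror is near this point.

All other mirrors are met beyond the selectors and the tuners of $p$. If $Z_1\in\Z$, then $Z_2\in2\Z+\frac34$ and $Z_3\in\Z+\frac34$, whereas the rows lie in $2\Z-\frac14$. If $Z_2\in\Z$, then $Z_1,Z_3\in\frac12\Z+\frac18$. On a row, $Z_1\in\Z+\frac12$ and $Z_3\in\Z+\frac14$. In each case the margin exceeds $\frac1{20}$, also after moving across a strip of width $\frac1{100}$.
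\end{proof}

\section{Induction argument and convergence}\label{sec induct}

Define amplitudes by $a_{n+1}=16C_0\,2^{-n}\delta_n\delta_n'a_n$, starting from the value $1$ at a fixed large index. Since $r_nN_n=2^{2n+o(n)}$, we have $\delta_n\delta_n'=2^{-n+o(n)}$. Therefore
\begin{equation}\label{amp}
a_n=2^{-n^2+o(n^2)},\qquad a_n\int|\omega|^j\Phi_n\,d\omega\le2^{(j-\alpha)n^2+o(n^2)}\quad\text{for each }j\ge0.
\end{equation}
A pulse $g$ is \emph{admissible at stage $n$} if
\[
|\hat g|\le a_n\Phi_n,\qquad\supp g\subset[-d_{n+1}/1000,\ d_{n+1}/1000].
\]
In particular, $\hat g$ is then negligible outside $\Omega_n$.

Let $\psi$ be smooth and nondecreasing, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. To a vertex $p\in P_n$ with an admissible pulse $g_p$ we associate
\[
W_p=g_p\big(\xi_+-\xi_+(p)\big)e_1,\qquad\psi_p=\psi\Big(\frac{t-t(p)}{d_{n+1}}\Big),\qquad F_p=4(\p_t\psi_p)W_p.
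\]
The medium vanishes near $\supp F_p$, and $F_p=\LL_0(\psi_pW_p)$.

\subsection{One stage}

\begin{proposition}\label{prop step}
Let $n_0\le n\le m$, let $p\in P_n$, and let $g_p$ be admissible at stage $n$. There exist pulses $g_{p'}$, admissible at stage $n+1$, for the children $p'$ of $p$, and smooth functions $w_p$, $G_p$ supported within distance $d_n/10$ of $p$, such that
\begin{equation}\label{step}
\LL_{s^m}w_p+\p_xG_p=F_p-\sum_{p'}F_{p'}.
\end{equation}
They have the following properties.
\begin{enumerate}[label=\rm(\roman*)]
\item $\|\nabla^jw_p\|_{L^\infty}\le2^{(j-\alpha)n^2+o(n^2)}$ for $j=0,1$.
\item $G_p=\sum_{n'=n}^mG_{p,n'}$, where $G_{p,n'}$ is negligible at stage $n'$ in every $C^j$. On $\supp G_p$, we have $|\nabla^jw_p|\le2^{C_jn^2}$ for every $j$.
\item $G_p=0$ for $t\le t(p)+2d_{n+1}$. Within distance $d_{n+1}/10$ of a child $p'$, we have $G_p=0$ and $w_p=(1-\psi_{p'})W_{p'}$.
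\end{enumerate}
\end{proposition}

\begin{proof}
We start with $\psi_pW_p$ and follow the wave along the skeleton. Between mirrors we use the exact fast and slow waves, including \eqref{tuned}. At each mirror we use Lemma \ref{lem cross}. An outgoing wave which does not follow a segment of the skeleton is cut off in the interval given by Lemma \ref{lem geom}(b), at the stage of that mirror. The wave on (S2) is cut off at stage $n$ at the end of this segment. We must check that the waves stay close to the skeleton, and that those which are cut off are negligible.

\smallskip\noindent{\bf Step 1. Supports.}
Measure the width of a wave as the largest value of $|\xi_\pm-\xi_\pm(\text{skeleton})|$ on its support. Crossing a mirror of thickness $\ell$ increases the width by at most $C\ell$. A conversion along the skeleton divides it by at least $2$, again up to $C\ell$. By Lemma \ref{lem geom}(b) and \eqref{sizes}, the total thickness of the mirrors met along any path in the skeleton is at most
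\[
Cd_n\sum_{n'\ge n}\frac{\ell_{n'}}{d_{n'+1}}=o(d_{n+2}).
\]
The tuners displace the fast wave by at most $CN\gamma_nd=o(d_{n+2})$. Thus all widths along the skeleton are at most $d/1000+o(d)$. After the staircase they are at most $4^{-n}d+o(d_{n+2})$, which is $o(d_{n+2})$ because $4^{-n}L_{n+1}\to0$.

Each crossing, and the cutoff that follows it, therefore takes place in the neighborhood described in Lemma \ref{lem geom}(d). So Lemma \ref{lem cross} applies at every crossing, and all the cutoffs are made where $s^m=0$.

\smallskip\noindent{\bf Step 2. The staircase.}
At each of the $2n$ corners, the part of the pulse which comes from $\Omega_n$ satisfies $||k|/\kappa-1|\le\gamma_n$, and the rest is negligible. By Lemma \ref{lem total} the transmitted wave is negligible. By \eqref{scatter}, the pulse $g$ which leaves the staircase satisfies
\begin{equation}\label{after stair}
|\hat g(\omega)|\le2^{-n}a_n\Phi_n(4^{-n}\omega).
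\end{equation}
The same bound holds all along (S2), since $|T|\le1$ and the tuners only translate the pulse.

\smallskip\noindent{\bf Step 3. The selectors.}
At $X_i$ we have $|k|/\kappa_i=|\omega|/\nu_i$. Each $\omega\in4^n\Omega_n$ satisfies $||\omega|/\nu_i-1|\le\sigma$ for all the sites of some color, hence for at least $r_n$ sites. By Lemma \ref{lem elem}(b), the product of the transmission coefficients at $\omega$ has modulus at most
\[
(1-\delta_n^2/16)^{r_n/2}\le e^{-K/32}.
\]
So the wave left at the end of (S2) is negligible.

Let $h$ be the slow pulse emitted at $X_i$, and put $\Lambda_i=4^n(2+\theta_i)$. By \eqref{after stair} and Lemma \ref{lem elem}(a),
\begin{equation}\label{slow bound}
|\hat h(\omega)|\le a_n\Phi_n(\omega/\Lambda_i)\quad\text{for all }\omega,\qquad
|\hat h(\omega)|\le4\delta_n2^{-n}a_n\quad\text{on }\Lambda_i\Omega_n.
\end{equation}
Since $(2+\theta_i)\nu_i=\nu'$ and $K^3\sigma=\gamma_{n+1}/K$, Lemma \ref{lem elem}(c) shows that
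\begin{equation}\label{slow band}
\hat h\text{ is negligible outside }\Omega'=\big\{\omega:\ \big||\omega|/\nu'-1\big|\le\gamma_{n+1}/K\big\}.
\end{equation}
This band does not depend on $i$. Both \eqref{slow bound} and \eqref{slow band} persist along the slow segment, again because $|T|\le1$.

\smallskip\noindent{\bf Step 4. Transparent crossings.}
The slow wave crosses each later selector $i'$ at a place where $s_3=0$. There the selector acts as an elementary mirror of strength $\delta_n(1+O(\gamma_n))$, and for $\omega\in\Omega'$,
\[
\frac{|k|}{\kappa_{i'}}=\frac{|\omega|}{\nu'}\Big(1-\frac{\theta_{i'}}{2+2\theta_{i'}}\Big)\le1-\frac{\gamma_n}4\le1-K^3\sigma.
\]
By Lemma \ref{lem elem}(c) and \eqref{slow band}, the converted wave is negligible at stage $n$.

The slow wave also crosses mirrors of stages $n'>n$. We claim that the converted wave is negligible at stage $n'$. For $|\omega|\le\frac23\lambda_{n'}$ we have $|k|\le\frac23\kappa$. Applying Lemma \ref{lem elem}(c) with $K_{n'}$ to each elementary component of the mirror gives
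\[
|R|\le C5^{J_{n'}}e^{-K_{n'}/2},
\]
which is negligible at stage $n'$. For $|\omega|>\frac23\lambda_{n'}\ge\frac43\nu'$, the bound \eqref{slow bound} gives
\[
|\hat h(\omega)|\le a_n\exp\big(-n^3-|\omega/\lambda_{n+1}|^{1/3}\big).
\]
This tail is negligible at stage $n'$. If $n'=n+1$, this is due to the factor $e^{-n^3}$. If $n'\ge n+2$, it is due to $\lambda_{n'}/\lambda_{n+1}\ge4^{n'}$. The claim follows.

\smallskip\noindent{\bf Step 5. The rows.}
For $\omega\in\Omega'$, Lemma \ref{lem elem}(b) applies to each of the $N$ rows. The product of their transmission coefficients has modulus at most $e^{-K/32}$. So the slow wave left after the last row is negligible.

Let $\tilde g$ be the fast pulse emitted at $X_{ij}$, centered on the segment (S4). By \eqref{slow bound} and Lemma \ref{lem elem}(a), we have $|\hat{\tilde g}|\le16\delta_n\delta_n'2^{-n}a_n$ everywhere. Here we use $e^{-n^3}\le2^{-n}\delta_n\delta_n'$ for the frequencies which do not come from $\Omega_n$. By \eqref{slow band}, $\hat{\tilde g}$ is negligible outside
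\[
2\Omega'\subset\big\{||\omega|/\lambda_{n+1}-1|\le\gamma_{n+1}/2\big\}.
\]
For the corresponding child $p'$, set $g_{p'}=\varphi_{n+1}*\tilde g$. By Lemma \ref{lem filter}, $|\hat g_{p'}|\le a_{n+1}\Phi_{n+1}$, and $\tilde g-g_{p'}$ is negligible. By Step 1, $g_{p'}$ is supported in an interval of radius $o(d_{n+2})+\ell_n=o(d_{n+2})$. Thus $g_{p'}$ is admissible.

We cut off the wave $\tilde g-g_{p'}$ just after the row, at stage $n$. The remaining wave is $W_{p'}$, and we multiply it by $1-\psi_{p'}$. This completes the definition of $w_p$.

\smallskip\noindent{\bf Step 6. Bounds.}
Let $G_{p,n'}$ be the sum of the terms $G$ produced by the cutoffs at stage $n'$. Then \eqref{step} holds. There are at most $2^{O(n'^2)}$ such terms, so $G_{p,n'}$ is negligible at stage $n'$. For the same reason, the sum of all the waves being cut off is bounded in every $C^j$ by a quantity negligible at stage $n$.

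The skeleton has $2^{O(n)}$ segments. Every pulse on it is obtained from $g_p$ by a dilation of ratio $2^{O(n)}$ and a bounded Fourier multiplier. So \eqref{amp} and \eqref{cross bound} give (i). The cutoffs $\psi_p$ and $\psi_{p'}$ are harmless, because $1/d_{n+2}\le\lambda_n$ for large $n$.

Near $\supp G_p$ the medium vanishes. There $w_p$ is a sum of free waves on the skeleton and of waves being cut off, and \eqref{amp} gives the bound on all derivatives in (ii).

Finally, the first cutoff is made near the corner $Y=(2,1)$, where $t=t(p)+4d$. The children lie on the lines $2Z_1-Z_2=6i$, at distance at least $d/4$ from the slow segments. This gives (iii).
\end{proof}

\subsection{Convergence and proof of Theorem \ref{thm ex}}
At the root take
\[
g_0=\frac{a_{n_0}}{C_0\lambda_{n_0}}\,\varphi_{n_0}'.
\]
By Lemma \ref{lem filter} this pulse is admissible, and $\|g_0\|_{L^2}^2\ge2^{-Cn_0^2}$. Fix $m$, apply Proposition \ref{prop step} at the stages $n_0,\dots,m$, and set
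\[
w^m=(1-\psi_0)W_0+\sum_{n=n_0}^m\sum_{p\in P_n}w_p,\qquad G^m=\sum_{n=n_0}^m\sum_{p\in P_n}G_p,
\]
where $W_0$ and $\psi_0$ belong to the root. The equations \eqref{step} telescope to
\begin{equation}\label{approx}
\LL_{s^m}w^m+\p_xG^m=-\sum_{p\in P_{m+1}}F_p.
\end{equation}

The functions $w_p$ of one stage have disjoint supports. So (i) and interpolation give
\[
\|w^m\|_{C^\beta}\le\sum_{n\ge n_0}2^{(\beta-\alpha)n^2+o(n^2)}\qquad\text{for }\beta<\alpha.
\]
By (iii), $w^m=w_p$ near $\supp G_p$. We also have
\begin{equation}\label{count}
|P_n|\le\prod_{j<n}N_j^2=2^{(1+\alpha)n^2+o(n^2)}.
\end{equation}
Hence (ii) shows that $G^m$, $w^m\cdot\p_tG^m$ and $w^m\cdot\p_xG^m$ are negligible at stage $n_0$ in every $C^j$, uniformly in $m$.

The right side of \eqref{approx} tends to zero in distributions. Indeed, $F_p$ is the $x$-derivative of a function which is supported near $p$ and is bounded by $C\|g_p\|_{L^\infty}$, and these supports are disjoint.

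On $\supp F_p$, for $p\in P_{m+1}$, we have $w^m=(1-\psi_p)W_p$. By \eqref{energy},
\begin{equation}\label{energy m}
\p_t\big(\tfrac12w^m\cdot A^0(s^m)w^m\big)+\p_x\big(\tfrac12w^m\cdot A^1(s^m)w^m\big)=-w^m\cdot\p_xG^m-\mu^m,
\end{equation}
where
\[
\mu^m=\sum_{p\in P_{m+1}}4(\p_t\psi_p)(1-\psi_p)|W_p|^2\ge0.
\]
For $t\le0$ we have $w^m=W_0$, and its energy is $2\int g_0(t-2x)^2\,dx=\|g_0\|_{L^2}^2$. For $t\ge1$ we have $w^m=0$. Integrating \eqref{energy m}, we find for large $n_0$ that
\[
\int\mu^m=\|g_0\|_{L^2}^2-\int w^m\cdot\p_xG^m\in\big[\tfrac12\|g_0\|_{L^2}^2,\ 2\|g_0\|_{L^2}^2\big].
\]

We now let $m\to\infty$ along a subsequence. Then $w^m\to w$ uniformly, with $w\in C^{\alpha-}$. The functions $G^m$ and $w^m\cdot\nabla G^m$ converge in $C^\infty$ to $G$ and $w\cdot\nabla G$. The measures $\mu^m$ converge weakly to some $\mu\ge0$, and $\mu\ne0$ because they have a common compact support.

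By \eqref{s holder} and \eqref{approx}, the pair $(w,s)$ solves \eqref{example}. Each $s_k$ is a traveling wave, so $\p_t|s|^2+\p_x(s\cdot\Gamma s)=0$. Together with the limit of \eqref{energy m}, this gives the identity in Theorem \ref{thm ex}(iii).

For every $n$, the support of $\mu$ is covered by the balls of radius $d_n$ centered at the points of $P_n$. Taking $n=n_0+1$ shows that it lies in $\{t>0\}$. By \eqref{sizes} and \eqref{count}, its Hausdorff dimension is at most $(1+\alpha)/(1-\alpha)$. The smallness statements hold when $n_0$ is large. Theorem \ref{thm ex} is proved.\qed

\section{Absorbing the source}\label{sec source}

We add two unknowns $z=(z_1,z_2)$ which record the position in space-time. The source then becomes a function of the state. The work done by the source must be compensated in the entropy balance, and this is where we use the smoothness of $w\cdot\nabla G$.

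Let $\Gamma'=\diag(2,-2)$. Consider \eqref{example} with $G=0$, together with $\p_tz+\Gamma'\p_xz=0$. This $7\times7$ system has the speeds $-2,-1,0,\frac15,\frac12,1,2$ at the origin. Fix a ball $\mathcal V$ of radius $r$, in the variables $(V,s,z)$, on whose closure it is strictly hyperbolic and $\eta_0+\frac12|z|^2$ has a positive definite Hessian.

Take $(w,s,G)$ from Theorem \ref{thm ex} with $\epsilon\ll r$, and denote this particular function $w$ by $\bar w$. Regard $\bar w$ and $G$ as functions of $(z_1,z_2)=(x-2t,x+2t)$, and define
\[
\Pi_i(z)=\bar w\cdot\p_{z_i}G,\qquad
E(z)=\frac{|z|^2}2+\frac14\int_{-\infty}^{z_2}\Pi_2(z_1,b)\,db-\frac14\int_{-\infty}^{z_1}\Pi_1(b,z_2)\,db.
\]
By Theorem \ref{thm ex}(ii), $\Pi$ is smooth and compactly supported, and $E-\frac12|z|^2$ is $O(\epsilon)$ in $C^3$. With $w=A^0(s)^{-1}V$ again denoting the unknown, our system is
\begin{equation}\label{final}
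\left\{\begin{aligned}
&\p_tV+\p_x\big(A^1(s)w+G(z)\big)=0,\\
&\p_ts+\p_x(\Gamma s)=0,\\
&\p_tz+\p_x\big(\Gamma'z+\mathcal P\big)=0,
\end{aligned}\right.
\qquad\mathcal P=(D^2E(z))^{-1}\big(DG(z)^{\mathsf T}w-\Pi(z)\big).
\end{equation}
Its flux $f$ is a $C^\infty$ function of $u=(V,s,z)$ alone.

\begin{proposition}\label{prop final}
For small $\epsilon$, the system \eqref{final} is strictly hyperbolic on $\mathcal V$, and $\eta=\eta_0+E(z)$ is a uniformly convex entropy. It has an entropy solution $u\in C^{\alpha-}(\R^2)$ whose dissipation is the measure $\mu$ of Theorem \ref{thm ex}.
\end{proposition}

\begin{proof}
The flux differs from the unperturbed one by $O(\epsilon)$ in $C^1(\mathcal V)$, and the entropy by $O(\epsilon)$ in $C^2(\mathcal V)$. So strict hyperbolicity and uniform convexity persist.

We have $\p_V\eta=w$. As one-forms on $\mathcal V$,
\[
D\eta\cdot df=dq_0+w\cdot dG+\nabla E\cdot\Gamma'dz+\nabla E\cdot d\mathcal P.
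\]
By the definition of $\mathcal P$,
\[
\nabla E\cdot d\mathcal P=d(\nabla E\cdot\mathcal P)-w\cdot dG+\Pi\cdot dz.
\]
The form $\nabla E\cdot\Gamma'dz+\Pi\cdot dz$ is closed, because $4\p_{z_1}\p_{z_2}E=\p_{z_1}\Pi_2-\p_{z_2}\Pi_1$. Write it as $dQ(z)$. Then $\eta$ is an entropy, with flux
\[
q=q_0+\nabla E\cdot\mathcal P+Q(z).
\]

Let $\zeta$ be smooth and nondecreasing, with $|\zeta|\le r/4$ and $\zeta(b)=b$ for $|b|\le r/8$. Set
\[
z=\big(\zeta(x-2t),\zeta(x+2t)\big),\qquad u=\big(A^0(s)\bar w,\,s,\,z\big).
\]
The supports of $G$ and $\Pi$ lie inside the square on which $\zeta$ is the identity. Hence $G(z(t,x))$ is the source of Theorem \ref{thm ex}, and $DG(z)^{\mathsf T}\bar w=\Pi(z)$ on all of $\R^2$. So $\mathcal P=0$ along $u$, and $u$ solves \eqref{final}. It takes values in a compact subset of $\mathcal V$. Finally,
\[
\p_tE(z)+\p_xQ(z)=\nabla E\cdot(\p_tz+\Gamma'\p_xz)+\Pi\cdot\p_xz=\bar w\cdot\p_xG.
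\]
Adding this to Theorem \ref{thm ex}(iii) gives $\p_t\eta(u)+\p_xq(u)=-\mu$.
\end{proof}

\section{Proof of Theorem \ref{thm dim}}\label{sec proof}

We first prove (i). Let $u\in C^\beta$ be an entropy solution. Let $v=u*\varrho_\ell$ be a mollification in $(t,x)$ at scale $\ell$, and put
\[
f(u|v)=f(u)-f(v)-Df(v)(u-v),\qquad\mathcal E=\p_tv+\p_xf(v).
\]
Then $|u-v|\le C\ell^\beta$ and $|\nabla v|\le C\ell^{\beta-1}$. At each point $y$,
\[
\mathcal E(y)=-\int\p_x\varrho_\ell(y')\,f\big(u(y-y')\,|\,v(y)\big)\,dy'=O(\ell^{2\beta-1}).
\]
The relative entropy and its flux are
\[
\begin{aligned}
\eta(u|v)&=\eta(u)-\eta(v)-D\eta(v)(u-v),\\
q(u;v)&=q(u)-q(v)-D\eta(v)(f(u)-f(v)).
\end{aligned}
\]
Both are $O(\ell^{2\beta})$. Since $D^2\eta\,Df$ is symmetric, we have in distributions
\[
\mu=-\p_t\eta(u|v)-\p_xq(u;v)-D^2\eta(v)\p_xv\cdot f(u|v)-D^2\eta(v)\mathcal E\cdot(u-v).
\]
The last two terms are $O(\ell^{3\beta-1})$. Test this identity with a cutoff adapted to a ball $B_b$ of radius $b\le1$, and choose $\ell=b^{1/(1-\beta)}$. This gives
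\[
\mu(B_b)\le C\big(b\,\ell^{2\beta}+b^2\ell^{3\beta-1}\big)\le Cb^{\frac{1+\beta}{1-\beta}}.
\]
So $\mu$ vanishes on Borel sets of dimension less than $\frac{1+\beta}{1-\beta}$. Letting $\beta\to\alpha$ proves (i).

For (ii), take the system and the solution of Proposition \ref{prop final}. The support of $\mu$ has dimension at most $D_\alpha$ by Theorem \ref{thm ex}. It has dimension at least $D_\alpha$ by (i), since $\mu\ne0$. This proves Theorem \ref{thm dim}, and with it Theorem \ref{thm main}.\qed

\appendix
\section{Calculation and estimates on the mirrors}\label{sec app}

\begin{proof}[Proof of Lemma \ref{lem elem}]
By symmetry we may assume $k\ge0$. We have $k\|\varsigma\|_{L^1}\le4\delta$, and $|\phi|$ is constant along solutions of \eqref{ZS}. This gives (a). Iterating the integral form of \eqref{ZS} gives
\begin{equation}\label{dyson}
R=\sum_{j\text{ odd}}(-ik)^j\int_{b_1>\dots>b_j}\ \prod_{l=1}^j\varsigma(b_l)\,e^{(-1)^{l+1}ikb_l}\,db.
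\end{equation}
The term of order $j$ is at most $(k\|\varsigma\|_{L^1})^j/j!$.

For (b), the first term equals
\[
-i\delta\frac k\kappa\Big(\hat\chi\Big(\frac{k-\kappa}{\sigma\kappa}\Big)+\hat\chi\Big(\frac{k+\kappa}{\sigma\kappa}\Big)\Big).
\]
We have $\hat\chi\ge\cos1>\frac12$ on $[-1,1]$, and the second summand tends to zero with $\sigma$. The other terms of \eqref{dyson} sum to $O(\delta^3)$. This proves (b).

For (c), multiply $\hat\chi$ by a smooth even cutoff which equals $1$ on $|\zeta|\le K^2/2$ and vanishes for $|\zeta|\ge K^2$. Call the resulting function $\chi^\flat$. By \eqref{gevrey},
\[
\|\chi-\chi^\flat\|_{L^1}\le C\|\hat\chi-\hat\chi^\flat\|_{H^1}\le Ce^{-K/2}.
\]
Let $\varsigma^\flat$ be the profile built from $\chi^\flat$. By Duhamel's formula and unitarity, the propagators of $\varsigma$ and $\varsigma^\flat$ differ by at most $Ce^{-K/2}$.

In the term of order $j$ of \eqref{dyson} for $\varsigma^\flat$, substitute $b_l=b-\tau_l$ with $\tau_1=0$. Since $j$ is odd, the integral in $b$ is a constant multiple of
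\[
\int e^{ikb}\prod_{l=1}^j\varsigma^\flat(b-\tau_l)\,db.
\]
The spectrum of this product lies within $jK^2\sigma\kappa$ of the odd multiples of $\kappa$. The distance from $k$ to these multiples is $\Delta\kappa\ge K^3\sigma\kappa$. So all the terms with $j<K$ vanish. The others sum to at most $\sum_{j\ge K}C^j/j!\le Ce^{-K}$. This proves (c).

For (d) we may assume $\Delta\le\sigma$. In the variable $b=\sigma\kappa y\in[-1,1]$, the lower left entry of the matrix in \eqref{ZS} is
\[
-i\frac\pi2\frac k\kappa\,\chi(b)\Big(e^{i(k-\kappa)b/(\sigma\kappa)}+e^{i(k+\kappa)b/(\sigma\kappa)}\Big).
\]
Compare with the system in which both off-diagonal entries equal $-i\frac\pi2\chi(b)$. For this system $T=\cos(\pi/2)=0$. In Duhamel's formula, the first exponential produces an error $O(\Delta/\sigma)$. The second produces an error $O(\sigma)$ after one integration by parts, since both propagators have bounded derivatives in $b$.
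\end{proof}

\begin{proof}[Proof of Lemma \ref{lem total}]
Write $J=J_n$, $\gamma=\gamma_n$ and $\sigma=50^J\gamma$, and let $|k/\kappa-1|\le\gamma$. The mirror $\varsigma_{\kappa,\sigma,\pi/2}$ has length $\ell=2/(\sigma\kappa)$. By Lemma \ref{lem elem}(d), it satisfies $|T|\le2^{-J}$ for large $n$.

Given a profile of length at most $\ell$, where $\ell\kappa$ is large, form the sum of its translates by $0=h_1<\dots<h_5$. Choose these so that $\ell\le h_{j+1}-h_j\le\ell+2\pi/\kappa$ and
\[
(\kappa h_1,\dots,\kappa h_5)\equiv\frac\pi6\,(0,5,2,5,0)\pmod{2\pi}.
\]
The new profile has length at most $6\ell$. Its coefficient $T_{\rm new}$ is the upper left entry of a product of five matrices, and is a sum of sixteen terms. Eleven of them contain at least three factors $T$ or $\bar T$.

Each of the other five contains exactly one such factor, coming from the $j$-th copy. This factor is $T$ for odd $j$, and $\bar T$ for even $j$. It is multiplied by
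\[
|R|^4e^{ik(h_{i_1}-h_{i_2}+h_{i_3}-h_{i_4})},
\]
where $i_1<\dots<i_4$ are the indices other than $j$. If $k$ is replaced by $\kappa$ in the exponent, the phases are $\frac{4\pi}3,0,-\frac{4\pi}3$ for $j=1,3,5$, and $\frac\pi2,-\frac\pi2$ for $j=2,4$. Both groups of exponentials sum to zero. Therefore
\[
|T_{\rm new}|\le\big(C\gamma\kappa\ell+11|T|^2\big)|T|.
\]

We repeat this operation $J$ times. At every step $\gamma\kappa\ell\le2\cdot6^J/50^J$, so each step multiplies $|T|$ by at most $2^{-J}$. The final profile has $|T|\le2^{-J^2}\le2^{-n^3}$, and its length is at most $2\cdot6^J/(\sigma\kappa)\le1/(\gamma\kappa)$.
\end{proof}

\end{document}
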